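\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section] \newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma} \newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Za}{\mathbb Z}
\newcommand{\Ra}{\mathbb R}
\newcommand{\Ma}{\mathcal M}
\newcommand{\Co}{\mathcal C}
\newcommand{\finpreuve}{\hfill $\Box$ \medskip}

\begin{document}

\title{{\sc Littlewood-Paley decompositions on arbitrary manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On any Riemannian manifold, the dyadic square function of the Laplacian gives an equivalent norm on $L^p$, for $p$ in an open range, exactly when the dyadic blocks are uniformly bounded in that range. The proof applies to all symmetric Markov generators. It reduces H\"ormander's multiplier theorem to a single scale, and shows that the angle of the $H^\infty$ calculus on $L^p$ is the angle of sectoriality.
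\end{abstract}

\section{Main results}

Let $L=-\Delta_g$ be the Laplace operator of a Riemannian manifold $(\Ma,g)$. Take real valued functions $\varphi_0\in C_0^\infty(\Ra)$ and $\varphi\in C_0^\infty(0,\infty)$ with
$$ \varphi_0(\lambda)+\sum_{k\geq0}\varphi(2^{-k}\lambda)=1,\qquad\lambda\geq0 . $$
The associated dyadic blocks and square function are
$$ A_0=\varphi_0(L),\qquad A_k=\varphi(2^{1-k}L)\quad(k\geq1),\qquad S_Lu=\Big(\sum_{k\geq0}|A_ku|^2\Big)^{1/2}. $$
We ask when the Littlewood-Paley equivalence
\begin{equation}
\|S_Lu\|_p\approx\|u\|_p \label{LP}
\end{equation}
holds. Bouclet \cite{Bo1} proved it on manifolds with ends of polynomial growth, and on more general ends after a modification of the measure. He also pointed out that it cannot always hold, since it forces
\begin{equation}
\sup_{k\geq0}\|A_k\|_{p\to p}<\infty , \label{blocs}
\end{equation}
which fails on the hyperbolic space for $p\ne2$ (see \cite{Tayl}). The purpose of this paper is to show that (\ref{blocs}) is the only obstruction, on every manifold.

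Compactly supported cutoffs are the ones used for dispersive equations \cite{BGT,Bo3,HSTZ}, and (\ref{blocs}) is the kind of estimate that a parametrix or the finite speed of propagation can provide, since it involves one frequency at a time. Summing over the frequencies has so far required a Calder\'on-Zygmund theory. This is available under volume doubling and heat kernel bounds \cite{DOS}, and on some non doubling spaces for which a covering lemma has been designed \cite{HeSt,Bo1}.

There is also a Littlewood-Paley theory which needs no geometry. It is due to Stein \cite{Stei} and Cowling \cite{Cowl}, and Carbonaro and Dragi\v cevi\'c \cite{CaDr} found its optimal universal angle; see \cite{CJLL,LLL} for recent endpoint estimates in the same spirit. That theory deals with holomorphic functions of $L$ and says nothing about the blocks $A_k$. The abstract multiplier theorems of Kriegler and Weis \cite{KrWe} do allow non holomorphic functions, but they assume $R$-bounds, which on $L^p$ are themselves square function estimates.

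The closest precedents are the theorems of Carbery \cite{Carb} and Seeger \cite{Seeg}: a sufficiently regular Fourier multiplier on $\Ra^n$ is bounded on $L^p$ if its dyadic pieces are uniformly bounded on $L^q$ and $|1/p-1/2|<|1/q-1/2|$. A criterion of this type on doubling spaces, under off-diagonal estimates, is given in \cite{SYY}. We prove such a principle with no metric at all. Our model is the Burkholder-Rosenthal inequality for martingales \cite{Burk}. We test the square function against a weight, as Stein does for $p>2$, and let the heat flow act on the weight. We then commute the multiplier with the square root of the evolved weight. The commutators are summable over the scales because they are controlled by the decrease of a Lebesgue norm of the weight along the flow.

We now turn to precise statements. From here on, $(\Ma,\mu)$ is a $\sigma$-finite standard Borel measure space, and estimates on $L^p=L^p(\Ma,\mu)$ are understood for functions in $L^2\cap L^p$.

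\begin{defi} A non negative self-adjoint operator $L$ on $L^2$ is called dominated if there is a strongly continuous semigroup $(P_t)_{t\geq0}$ of self-adjoint, positivity preserving operators on $L^2$, contracting the $L^\infty$ norm, such that
$$ |e^{-tL}u|\leq P_t|u|,\qquad t\geq0,\ u\in L^2 . $$
\end{defi}

Every symmetric sub-Markov generator is dominated, with $P_t=e^{-tL}$. This includes the Friedrichs Laplacian of any weighted Riemannian manifold, sub-Laplacians and graph Laplacians. Magnetic Schr\"odinger operators with non negative potentials are dominated too.

\begin{theo} \label{theoLP} Let $L\geq0$ be such that $L+c$ is dominated for some $c\geq0$, and let $2<q\leq\infty$. The equivalence (\ref{LP}) holds for all $p\in(q',q)$ if and only if (\ref{blocs}) holds for all $p\in(q',q)$.
\end{theo}

The modified Laplacian of \cite{Bo1} is a weighted Laplacian plus a bounded potential. Thus Theorem 1.2 of \cite{Bo1} follows directly from the bounds on the blocks obtained in \cite{Bo2}.

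Theorem \ref{theoLP} is a consequence of a multiplier theorem. For a function $m$ on $(0,\infty)$, we define $m(L)$ with the convention $m(0)=0$. We set
$$ \psi(z)=e^{-z}-e^{-2z},\qquad Q_t=\psi(tL), $$
and introduce the Mikhlin norms and the {\it single scale norms}
$$ \|m\|_{(N)}=\max_{j\leq N}\sup_{\lambda>0}|\lambda^jm^{(j)}(\lambda)|,\qquad [m]_p=\|m\|_{(0)}+\sup_{t>0}\|m(L)Q_t\|_{p\to p}. $$

\begin{theo} \label{theomult} Let $1\leq q\leq\infty$ and let $p$ lie strictly between $2$ and $q$. There are $N$ and $C$, depending only on $p$ and $q$, such that for all dominated $L$ and all $m\in C^N(0,\infty)$,
$$ \|m(L)\|_{p\to p}\leq C\big([m]_q+\|m\|_{(N)}\big). $$
\end{theo}

If the single scale bound holds for a whole class of functions, nothing is lost on $p$ and essentially nothing on the smoothness. Fix $\chi\in C_0^\infty(0,\infty)$, supported in $[1/2,2]$, with $\sum_{k\in\Za}\chi(2^{-k}\lambda)=1$. The H\"ormander norms are
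$$ \|m\|_{s,\gamma}=\sup_{t>0}\|\chi\,m(t\,\cdot)\|_{W^{s,\gamma}(\Ra)},\qquad1\leq\gamma\leq\infty . $$
We denote by $\Pi$ the orthogonal projection onto the kernel of $L$.

\begin{theo} \label{theoHorm} Let $L$ be dominated and $1<p<\infty$.
\begin{enumerate}
\item Assume that, for some $\gamma\in[1,\infty]$ and $s\geq1/\gamma$,
\begin{equation}
\sup_{t>0}\|F(tL)\|_{p\to p}\leq C\|F\|_{W^{s,\gamma}},\qquad F\in C_0^\infty(1/4,4). \label{uneechelle}
\end{equation}
Then $\|m(L)\|_{p\to p}\leq C_{s'}\|m\|_{s',\gamma}$ for all $s'>s$ and all continuous $m$.
\item The following properties are equivalent.
\begin{enumerate}
\item For each $F\in C_0^\infty(0,\infty)$, $\sup_{k\in\Za}\|F(2^{-k}L)\|_{p\to p}<\infty$.
\item For each real $\varphi\in C_0^\infty(0,\infty)$ with $\sum_{k\in\Za}\varphi(2^{-k}\lambda)=1$,
$$ \Big\|\Big(\sum_{k\in\Za}|\varphi(2^{-k}L)u|^2\Big)^{1/2}\Big\|_p\approx\|u-\Pi u\|_p . $$
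\item There is $N$ such that $\|m(L)\|_{p\to p}\lesssim\|m\|_{(N)}$ for all $m\in C^N(0,\infty)$.
\end{enumerate}
\end{enumerate}
\end{theo}

When the blocks are unbounded, one has to use holomorphic functions, and the same principle determines the best sector. Let $\Sigma_\theta=\{z\ne0 \ | \ |\arg z|<\theta\}$. The angle of sectoriality $\omega_p(L)$ is the infimum of the $\theta>0$ for which $\|z(z-L)^{-1}\|_{p\to p}$ is bounded for $z \ne 0$ outside $\Sigma_\theta$. The angle of the $H^\infty$ calculus $\omega_p^\infty(L)$ is the infimum of the $\theta>0$ for which $\|m(L)\|_{p\to p}\lesssim\sup_{\Sigma_\theta}|m|$ for all bounded holomorphic $m$ on $\Sigma_\theta$.

\begin{theo} \label{theoangle} Let $L$ be dominated and $1<p<\infty$.
\begin{enumerate}
\item We have $\omega_p^\infty(L)=\omega_p(L)$.
\item Let $0<\omega<\pi/2$ and assume that $\|e^{-zL}\|_{p\to p}$ is bounded for $|\arg z|\leq\pi/2-\omega$. If $m$ is bounded and holomorphic on $\Sigma_\omega$, with boundary values $m_\pm(\lambda)=m(e^{\pm i\omega}\lambda)$, then for all $s>1/2$
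$$ \|m(L)\|_{p\to p}\leq C_s\big(\|m_+\|_{s,2}+\|m_-\|_{s,2}\big). $$
\end{enumerate}
\end{theo}

For $p\neq2$, the assumption of the second item always holds with $\omega=\arcsin|1-2/p|$, by \cite{LiPe,Krie}. For this angle, Carbonaro and Dragi\v cevi\'c \cite{CaDr} obtained the conclusion with $s>3/2$ by a Bellman function method, and the order was later lowered to $s>1$ \cite{HaPa}. Theorem \ref{theoangle} lowers it to $s>1/2$ for dominated operators. Moreover, it replaces the universal angle by the optimal angle of each individual operator.

Whether the two angles agree for a general operator with an $H^\infty$ calculus was asked in \cite{CDMY}. There are counterexamples on a uniformly convex space \cite{Kalt} and on a closed subspace of $L^p$ \cite{KLW}, but we know of no earlier one on $L^p$ itself. The next proposition gives one, and shows that domination cannot be dropped from our results.

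\begin{prop} \label{contre} There is a self-adjoint operator $L\geq1$ on an $L^2$ space such that, for all $p\in(1,\infty)$ with $p\ne2$, property (a) of Theorem \ref{theoHorm} holds, property (c) fails, and
$$ 0=\omega_p(L)<\omega_p^\infty(L)\leq\pi/6 . $$
\end{prop}

We end with an application to modified Laplacians. Let $G/K$ be a symmetric space of non compact type and dimension $n$, and let $\lambda_*$ be the bottom of the spectrum of its Laplacian. Let $\nu$ be its rank plus twice the number of its indivisible positive roots.

\begin{coro} \label{corosym} Let $\Ma=\Gamma\backslash G/K$, with $\Gamma$ discrete and torsion free, and let $\phi$ be a positive solution of $-\Delta_g\phi=\lambda_*\phi$ on $\Ma$. Consider $L=\phi^{-1}(-\Delta_g-\lambda_*)\phi$ on $L^2(\Ma,\phi^2dg)$. Then, for $1<p<\infty$ and $s>\max(n,\nu)/2$,
$$ \|m(L)\|_{p\to p}\lesssim\|m\|_{s,2}, $$
and the Littlewood-Paley equivalence (b) holds on $L^p(\Ma,\phi^2dg)$.
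\end{coro}

For non compact $\Ma$, such a $\phi$ exists exactly when the spectrum of $-\Delta_g$ is contained in $[\lambda_*,\infty)$ \cite{Sull}. This covers all hyperbolic manifolds with critical exponent at most $(n-1)/2$, with or without cusps, and without any finiteness assumption on $\Gamma$. For trivial $\Gamma$ and a suitable $\phi$, the operator $L$ is the distinguished Laplacian of the Iwasawa group, studied in \cite{CGHM,HeSt,Hebi}.

All our results concern $1<p<\infty$; we make no claim about the weak type $(1,1)$.

\section{A substitute for the Calder\'on-Zygmund Theorem}

In this section and in the next one, $L$ is dominated by $(P_t)$ and $E_t=e^{-tL}$. Both $E_t$ and $P_t$ are contractions on all $L^p$ spaces. For $2\leq p\leq\infty$ we define $r=r(p)$ by
$$ \frac1p+\frac1r=\frac12 . $$

We use two classical theorems \cite{Stei,Cowl}, valid for $1<p<\infty$ with constants independent of $L$. The first one is the maximal inequality
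\begin{equation}
\big\|\sup_{t>0}P_t|u|\big\|_p\leq C_p\|u\|_p . \label{maximale}
\end{equation}
The second one says that $\|m(L)\|_{p\to p}\leq C_{p,\theta}\sup_{\Sigma_\theta}|m|$ for bounded holomorphic $m$, if $\theta>\pi|1/2-1/p|$. In particular $\omega_p(L)<\pi/2$. Applying it to the sums $\sum\pm\psi(t_kz)$, where $t_k=\sigma2^{-k}$ and $\sigma>0$, and using Khintchine's inequality, we get
\begin{equation}
\Big\|\Big(\sum_{k\in\Za}|Q_{t_k}u|^2\Big)^{1/2}\Big\|_p\leq C_p\|u\|_p . \label{Stein}
\end{equation}

We write $P_tu(x)=\int u(y)\,p_t(x,dy)$ with a sub-probability kernel. By symmetry,
\begin{equation}
\iint|F(x)-F(y)|^2p_t(x,dy)\,d\mu(x)+2\int|F|^2(1-P_t1)\,d\mu=2\langle(1-P_t)F,F\rangle \label{energie}
\end{equation}
for $F\in L^2$. The following lemma is a variant of the Stroock-Varopoulos inequality. It plays the part of the covering lemma.

\begin{lemm} \label{entropie} Let $2<r<\infty$ and $\alpha=r/2$. For all non negative $w\in L^1\cap L^\infty$ and all $\tau>0$,
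$$ \|(1-P_\tau)\sqrt w\|_r^r\leq C_r\big(\|w\|_\alpha^\alpha-\|P_\tau w\|_\alpha^\alpha\big). $$
\end{lemm}

\noindent {\it Proof.} Write $P=P_\tau$, $a=\sqrt w$ and $F=a^\alpha$, so that $\|F\|_2^2=\|w\|_\alpha^\alpha$. By Jensen's inequality,
$$ |(1-P)a(x)|^r\leq\int|a(x)-a(y)|^rp_\tau(x,dy)+a(x)^r(1-P1(x)). $$
Since $\alpha>1$, we have $|a(x)-a(y)|^\alpha\leq|F(x)-F(y)|$. Since $0\leq P\leq1$ on $L^2$, we have $1-P\leq1-P^2$. Hence (\ref{energie}) gives
$$ \|(1-P)a\|_r^r\leq2\langle(1-P)F,F\rangle\leq2\big(\|F\|_2^2-\|PF\|_2^2\big). $$
If $\alpha\geq2$, then $(Pw)^{\alpha/2}\leq PF$ by Jensen's inequality. Thus $\|Pw\|_\alpha^\alpha\leq\|PF\|_2^2$, and we are done. If $1<\alpha<2$, the inequalities of H\"older and Young give
$$ (Pw)^\alpha\leq(PF)^{2(\alpha-1)}(P(F^2))^{2-\alpha}\leq(\alpha-1)(PF)^2+(2-\alpha)P(F^2). $$
After integration, this yields $(\alpha-1)(\|F\|_2^2-\|PF\|_2^2)\leq\|w\|_\alpha^\alpha-\|Pw\|_\alpha^\alpha$. \finpreuve

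We next need a substitute for kernel estimates. Let $2<p<\infty$ and let $T$ be bounded on $L^2$ and on $L^p$. For $\tau\geq0$, we set
$$ \Co_p(T,\tau)=\sup\big\{\|[P_\tau b,T]f\|_2\ \big|\ \|b\|_r\leq1,\ \|f\|_p\leq1\big\}, $$
where $P_\tau b$ acts as a multiplication operator. By H\"older's inequality,
\begin{equation}
\Co_p(T,\tau)\leq\|T\|_{p\to p}+\|T\|_{2\to2}. \label{triviale}
\end{equation}
As the norm of a bilinear map $L^r\times L^p\to L^2$, the quantity $\Co_p(T,\tau)$ is a log-convex function of $1/p$, by the bilinear Riesz-Thorin theorem.

\begin{theo} \label{clef} Let $2<p<\infty$ and $t_k=\sigma2^{-k}$. Let $(T_k)_{k\in\Za}$ be operators of norm at most $A$ on $L^2$ and on $L^p$, such that
$$ \Co_p(T_k,2^\ell t_k)\leq\epsilon(\ell),\qquad k\in\Za,\ \ell\geq1 . $$
Then
$$ \Big\|\Big(\sum_k|E_{t_k}T_kf_k|^2\Big)^{1/2}\Big\|_p\leq C_p\Big(A+\sum_{i\geq0}2^{i/r}\epsilon(2^i)\Big)\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p . $$
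\end{theo}

\noindent {\it Proof.} We may assume that the series converges, that finitely many $f_k$ are non zero, and that $\|(\sum|f_k|^2)^{1/2}\|_p=1$. Since $p\geq2$, it follows that $\sum\|f_k\|_p^p\leq1$.

The exponent $\alpha=r/2$ is conjugate to $p/2$. It is therefore enough to bound
$$ I=\Big(\sum_k\int w\,|E_{t_k}T_kf_k|^2d\mu\Big)^{1/2} $$
for non negative $w\in L^1\cap L^\infty$ with $\|w\|_\alpha=1$. Set $a_k=(P_{t_k}w)^{1/2}$. Domination gives $|E_th|^2\leq P_t(|h|^2)$, and $P_t$ is symmetric, so
\begin{equation}
I\leq\Big(\sum_k\|a_kT_kf_k\|_2^2\Big)^{1/2}\leq\Big(\sum_k\|T_k(a_kf_k)\|_2^2\Big)^{1/2}+\Big(\sum_k\|[a_k,T_k]f_k\|_2^2\Big)^{1/2}. \label{deuxtermes}
\end{equation}
The first term on the right only requires the $L^2$ bound. Indeed, by (\ref{maximale}) on $L^\alpha$,
$$ \sum_k\|T_k(a_kf_k)\|_2^2\leq A^2\int\Big(\sup_kP_{t_k}w\Big)\sum_k|f_k|^2d\mu\leq C_pA^2 . $$

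For the second term, put $\tau_{k,-1}=0$ and $\tau_{k,i}=2^{2^i}t_k$ for $i\geq0$. Define
$$ b_{k,i}=\big(1-P_{\tau_{k,i+1}-\tau_{k,i}}\big)a_k,\qquad i\geq-1 . $$
For each $J\geq0$ we then have
$$ a_k=\sum_{i=-1}^{J-1}P_{\tau_{k,i}}b_{k,i}+P_{\tau_{k,J}}a_k . $$
The last term contributes at most $\epsilon(2^J)\|f_k\|_p$ to the norm of the commutator, and this tends to $0$ as $J\to\infty$. Using (\ref{triviale}) for $i=-1$, we obtain
\begin{equation}
\|[a_k,T_k]f_k\|_2\leq\Big(2A\|b_{k,-1}\|_r+\sum_{i\geq0}\epsilon(2^i)\|b_{k,i}\|_r\Big)\|f_k\|_p . \label{commutateur}
\end{equation}
The function $H(t)=\|P_tw\|_\alpha^\alpha$ is non increasing, with values in $[0,1]$. If $n_i=2^{i+1}+1$, then $t_k+\tau_{k,i+1}\leq t_{k-n_i}$. Lemma \ref{entropie}, applied to $P_{t_k}w$, thus gives a telescoping sum,
$$ \sum_k\|b_{k,i}\|_r^r\leq C_p\sum_k\big(H(t_k)-H(t_{k-n_i})\big)\leq C_pn_i . $$
By H\"older's inequality in $k$,
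$$ \Big(\sum_k\|b_{k,i}\|_r^2\|f_k\|_p^2\Big)^{1/2}\leq\Big(\sum_k\|b_{k,i}\|_r^r\Big)^{1/r}\Big(\sum_k\|f_k\|_p^p\Big)^{1/p}\leq C_p2^{i/r}. $$
Taking the $\ell^2$ norm in $k$ of (\ref{commutateur}) and returning to (\ref{deuxtermes}) gives the result. \finpreuve

\begin{coro} \label{coroclef} Let $2<p<\infty$ and let $n\geq1$ be an integer. Assume that $[m]_p\leq A$ and that $\Co_p(m(L)Q_t^n,2^\ell t)\leq\epsilon(\ell)$ for all $t>0$ and $\ell\geq1$. Then
$$ \|m(L)\|_{p\to p}\leq C_{p,n}\Big(A+\sum_{i\geq0}2^{i/r}\epsilon(2^i)\Big). $$
\end{coro}

\noindent {\it Proof.} The operators $T(t)=m(L)Q_t^n$ have norm at most $2^nA$ on $L^2$ and on $L^p$. Let $c_n=\int_0^\infty e^{-t}\psi(t)^{n+2}dt/t>0$. By the Spectral Theorem, with $t_k=\sigma2^{-k}$,
$$ c_n\langle m(L)u,v\rangle=\int_1^2\sum_{k\in\Za}\big\langle E_{t_k}T(t_k)Q_{t_k}u,Q_{t_k}v\big\rangle\frac{d\sigma}\sigma . $$
For each $\sigma$, we use the Cauchy-Schwarz inequality in $k$ and H\"older's inequality on $\Ma$. We conclude with Theorem \ref{clef} for $f_k=Q_{t_k}u$, and with (\ref{Stein}) on $L^p$ and $L^{p'}$. \finpreuve

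\section{Commutator estimates}

We now check the assumption of Corollary \ref{coroclef}, first for smooth multipliers and then for holomorphic ones. Commutators of functions of Schr\"odinger operators are a classical tool for $L^p$ bounds, see for instance \cite{JeNa}. The difference here is that $P_\tau b$ satisfies no pointwise gradient estimate. Everything will be deduced from the following integrated one.

\begin{lemm} \label{base} For $2<p<\infty$ and $t,\tau>0$, we have $\Co_p(E_t,\tau)\leq2(t/\tau)^{1/r}$.
\end{lemm}

\noindent {\it Proof.} Let $c$ and $f$ be integrable simple functions. On the set where $c$ takes the value $\lambda$, we have $[c,E_t]f=E_t((\lambda-c)f)$. Hence
$$ |[c,E_t]f(x)|\leq\|f\|_\infty\int|c(x)-c(y)|\,p_t(x,dy). $$
By the Cauchy-Schwarz inequality and (\ref{energie}),
$$ \|[c,E_t]f\|_2^2\leq2\langle(1-P_t)c,c\rangle\|f\|_\infty^2 , $$
and this extends to all $c\in L^2$ by continuity. Take $c=P_\tau b$. Since $2(1-e^{-t\lambda})e^{-2\tau\lambda}\leq t/\tau$ for $\lambda\geq0$, we get
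$$ \|[P_\tau b,E_t]f\|_2\leq(t/\tau)^{1/2}\|b\|_2\|f\|_\infty . $$
On the other hand, $\|[P_\tau b,E_t]f\|_2\leq2\|b\|_\infty\|f\|_2$. The lemma follows by bilinear interpolation. \finpreuve

\begin{prop} \label{lisse} Let $2<p<q<\infty$. There are $N$ and $C$, depending only on $p$ and $q$, with the following property. If $G\in C^N(\Ra)$ is supported in $[0,1]$, with $\|G\|_{C^N}\leq1$ and $\|G(E_t)\|_{q\to q}\leq1$, then
$$ \Co_p(G(E_t),2^\ell t)\leq C/\ell,\qquad\ell\geq1 . $$
\end{prop}

\noindent {\it Proof.} Write $E=E_t$, $T=G(E)$ and $\tau=2^\ell t$. By (\ref{triviale}), we may assume that $\ell$ is large. Let $n=\lceil\sqrt\ell\,\rceil$ and define $p_1$ by $r(p_1)=n\,r(q)$. Then $2<p_1<p$, and for any operator $U$
\begin{equation}
\|U\|_{p_1\to p_1}\leq\|U\|_{2\to2}^{1-1/n}\|U\|_{q\to q}^{1/n}. \label{RT}
\end{equation}
Take $N\geq3$ and expand $G(x)=\sum_jg_je^{ijx}$ on $[-\pi,\pi]$, so that $|g_j|\lesssim(1+|j|)^{-N}$. We split $T=T'+T''$, with $T'=\sum_{|j|\leq n}g_je^{ijE}$.

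For real $u$, the operator $e^{iuE}$ is unitary on $L^2$ and has norm at most $e^{|u|}$ on $L^q$. By (\ref{RT}), its norm on $L^{p_1}$ is at most $e$ when $|u|\leq n$. Duhamel's formula
$$ [c,e^{ijE}]=i\int_0^je^{i(j-u)E}[c,E]e^{iuE}du $$
and Lemma \ref{base} therefore give
$$ \Co_{p_1}(T',\tau)\lesssim2^{-\ell/r(p_1)}\sum_j|jg_j|\lesssim2^{-\sqrt\ell/(2r(q))}. $$

For the remainder, we have $\|T''\|_{2\to2}\lesssim n^{1-N}$ and $\|T''\|_{q\to q}\leq1+\|T'\|_{q\to q}\lesssim e^n$. Since $n\geq2$, (\ref{RT}) and (\ref{triviale}) yield $\Co_{p_1}(T'',\tau)\lesssim n^{(1-N)/2}$. Altogether,
$$ \Co_{p_1}(T,\tau)\lesssim\ell^{(1-N)/4},\qquad\Co_q(T,\tau)\leq2 . $$
Define $\vartheta\in(0,1)$ by $1/r(p)=(1-\vartheta)/r(p_1)+\vartheta/r(q)$. Then $\vartheta\leq r(q)/r(p)<1$, uniformly in $\ell$. By interpolation,
$$ \Co_p(T,\tau)\lesssim\ell^{-(N-1)(1-r(q)/r(p))/4}, $$
and it remains to choose $N$ large enough. \finpreuve

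For holomorphic multipliers we use the resolvent. We set
$$ K_p(\theta)=1+\sup_{\arg z=\pm\theta}\|z(z-L)^{-1}\|_{p\to p}. $$
The next bound involves the same power of a logarithm as Seeger's Euclidean theorem \cite{Seeg}.

\begin{prop} \label{log} Let $1<p<\infty$ and $0<\theta\leq\theta_0<\pi/2$. Let $m$ be bounded and holomorphic on a sector larger than $\Sigma_\theta$, and let $B<\infty$ satisfy $B\geq\theta^{-1}K_p(\theta)\sup_{\Sigma_\theta}|m|$. Then $[m]_p\leq CB$. Moreover, if $[m]_p\leq A$, then
$$ \|m(L)\|_{p\to p}\leq CA\big(\log(2+B/A)\big)^{|1/2-1/p|}. $$
The constant $C$ depends only on $p$ and $\theta_0$.
\end{prop}

\noindent {\it Proof.} The case $p=2$ is trivial. By duality, replacing $m(z)$ by $\overline{m(\bar z)}$, we may assume that $p>2$. Cauchy's formula
\begin{equation}
m(L)Q_t=\frac1{2\pi i}\int_{\partial\Sigma_\theta}m(z)\psi(tz)(z-L)^{-1}dz \label{Cauchy}
\end{equation}
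and the bound $|\psi(z)|\lesssim\min(|z|,|z|^{-1})$ on $\Sigma_{\theta_0}$ give $[m]_p\leq CB$.

For $z \ne 0$ on the contour, let $V=(z+|z|)(z-L)^{-1}-1$. Then $\|V\|_{p\to p}\leq2K_p(\theta)$ and $\|V\|_{2\to2}\lesssim\theta^{-1}$. On $L^2$, the inverse of $V$ is $(z+|z|)(|z|+L)^{-1}-1$. The identity $[c,V]=-V[c,V^{-1}]V$ thus reads
$$ [c,(z-L)^{-1}]=-V\,[c,(|z|+L)^{-1}]\,V . $$
Since $(|z|+L)^{-1}=\int_0^\infty e^{-u|z|}E_u\,du$, Lemma \ref{base} gives
$$ \Co_p((z-L)^{-1},\tau)\lesssim\theta^{-1}K_p(\theta)\,|z|^{-1}(\tau|z|)^{-1/r}. $$
Inserting this into (\ref{Cauchy}), we get $\Co_p(m(L)Q_t,\tau)\leq CB(t/\tau)^{1/r}$.

By (\ref{triviale}), Corollary \ref{coroclef} now applies with $n=1$ and $\epsilon(\ell)=C\min(A,B2^{-\ell/r})$. Let $\ell_0=2r\log_2(2+B/A)$. For $\ell>\ell_0$ we have $B2^{-\ell/r}\leq A2^{-\ell/(2r)}$, hence
$$ \sum_{i\geq0}2^{i/r}\epsilon(2^i)\lesssim A\sum_{2^i\leq\ell_0}2^{i/r}+A\sum_{i\geq0}2^{i/r}2^{-2^i/(2r)}\lesssim A\,\ell_0^{1/r}. $$
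This is the stated bound. \finpreuve

\section{Proofs of the main results}

\subsection{Proof of Theorems \ref{theoLP} and \ref{theomult}}

\noindent {\it Proof of Theorem \ref{theomult}.} By duality we may assume that $2<p<q$. By interpolation with $L^2$, we may decrease $q$ so that it is finite, and we have $[m]_p\lesssim[m]_q$. Let $N$ be given by Proposition \ref{lisse} and normalize $[m]_q+\|m\|_{(N)}=1$.

We have $m(L)Q_t^{N+1}=G_t(E_t)$, where $G_t$ vanishes outside $(0,1)$ and
$$ G_t(x)=m(-t^{-1}\log x)\,\big(x(1-x)\big)^{N+1},\qquad0<x<1 . $$
Since $|\log x|\geq1-x$, the derivative of order $j\leq N$ of the first factor is $O((x(1-x))^{-j})$, uniformly in $t$. Hence $G_t$ is bounded in $C^N(\Ra)$. We also have $\|G_t(E_t)\|_{q\to q}\leq2^N$. By Proposition \ref{lisse}, Corollary \ref{coroclef} applies with $n=N+1$ and $\epsilon(\ell)=C/\ell$. The series $\sum2^{i/r}2^{-i}$ converges, which proves the theorem. \finpreuve

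\noindent {\it Proof of Theorem \ref{theoLP}.} The necessity of (\ref{blocs}) is clear, since $|A_ku|\leq S_Lu$.

For the converse, we may assume that $c>0$. We shall apply Theorem \ref{theomult} to $L+c$, so that $Q_t=\psi(t(L+c))$ in this proof. Let $2<p<q_1<q_2<q$. Any finite sum $\sum\pm A_k$ is of the form $m(L+c)$, with $\|m\|_{(N)}$ bounded independently of the signs and of the number of terms. On the spectral support of $A_k$ we have $L+c\approx2^k$, so
$$ \|A_kQ_t\|_{2\to2}\lesssim\min(2^kt,(2^kt)^{-1}),\qquad\|A_kQ_t\|_{q_2\to q_2}\lesssim1 . $$
By interpolation, $\sum_k\|A_kQ_t\|_{q_1\to q_1}\lesssim1$, that is $[m]_{q_1}\lesssim1$.

Theorem \ref{theomult} shows that the sums $\sum\pm A_k$ are uniformly bounded on $L^p$. As they are self-adjoint, this holds for all $p\in(q',q)$. Khintchine's inequality then gives $\|S_Lu\|_p\lesssim\|u\|_p$ in this range. Finally, there is $n_0$ such that $A_jA_k=0$ for $|j-k|>n_0$, so
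\begin{equation}
|\langle u,v\rangle|\leq\sum_{|j-k|\leq n_0}|\langle A_ju,A_kv\rangle|\lesssim\|S_Lu\|_p\|S_Lv\|_{p'}\lesssim\|S_Lu\|_p\|v\|_{p'}. \label{dualite}
\end{equation}
This is the lower bound. \finpreuve

\subsection{Proof of Theorems \ref{theoHorm} and \ref{theoangle}}

We decompose the multiplier according to its oscillation in $\log\lambda$. Let $\beta_0\in C_0^\infty(-2,2)$ be even and equal to $1$ on $[-1,1]$, and let $\beta_j(\xi)=\beta_0(2^{-j}\xi)-\beta_0(2^{1-j}\xi)$ for $j\geq1$. Denoting by $\check\beta_j$ the inverse Fourier transform, we set
$$ m_j(\lambda)=\int_\Ra m(e^{-u}\lambda)\check\beta_j(u)\,du . $$
In the variable $u=\log\lambda$, the H\"ormander norms are uniformly local Sobolev norms, and the $m_j$ are the usual dyadic pieces of $m$ on $\Ra$. We therefore have the standard estimate
\begin{equation}
\|m_j\|_{(0)}+\|m_j\|_{s,\gamma}\lesssim2^{-\varepsilon j}\|m\|_{s',\gamma},\qquad s'>s\geq1/\gamma , \label{Sobolev}
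\end{equation}
for some $\varepsilon>0$. Also, by the support of $\chi$ and the decay of $\psi$, for $|y|<\pi/2$ and any function $h$,
\begin{equation}
\sum_{k\in\Za}\big\|\chi\,h(2^k\cdot)\,\psi(e^{iy}2^kt\,\cdot)\big\|_{W^{s,\gamma}}\leq C_y\|h\|_{s,\gamma},\qquad t>0 . \label{somme}
\end{equation}

\begin{lemm} \label{Mellin} Let $1<p<\infty$ and $0\leq\omega<\pi/2$. Assume that $K_p(\omega+\delta)\lesssim\delta^{-M}$ for some $M$ and all small $\delta>0$. Let $m$ be continuous on $(0,\infty)$ if $\omega=0$, and holomorphic on $\Sigma_\omega$ if $\omega>0$, with $|m|\leq1$. If $[m_j]_p\leq2^{-\varepsilon j}$ for all $j\geq0$, then $\|m(L)\|_{p\to p}\leq C$, with $C$ independent of $m$.
\end{lemm}

\noindent {\it Proof.} Let $y=0$ or $|y|<\omega$. The function $u\mapsto m_j(e^{u+iy})$ is bounded by a constant, and its Fourier transform is supported in $[-2^{j+1},2^{j+1}]$. It is thus entire and $O(\exp(2^{j+1}|{\rm Im}\,u|))$.

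Let $\delta_j=\delta_02^{-j}$, with $\delta_0$ small. It follows that $m_j$ is holomorphic on $\Sigma_{\omega+2\delta_j}$ and bounded there, uniformly in $j$. We apply Proposition \ref{log} with $\theta=\omega+\delta_j$, $A=2^{-\varepsilon j}$ and $B=C2^{(M+1)j}$. This gives $\|m_j(L)\|_{p\to p}\lesssim2^{-\varepsilon j}(1+j)^{1/2}$. Since $m=\sum m_j$ uniformly on $(0,\infty)$, the result follows by summation. \finpreuve

\noindent {\it Proof of Theorem \ref{theoHorm}.} Assume (\ref{uneechelle}) and take an integer $N>s$. For $z=e^{\pm i\delta}/t$ with $0<\delta\leq\pi$, we write
\begin{equation}
z(z-L)^{-1}=(1+tL)^{-1}+h(tL),\qquad h(\lambda)=\frac1{1-e^{\mp i\delta}\lambda}-\frac1{1+\lambda}. \label{resolvante}
\end{equation}
We have $\|\chi\,h(2^k\cdot)\|_{C^N}\lesssim\delta^{-N-1}2^{-|k|}$. Summing (\ref{uneechelle}) over $k\in\Za$ gives $K_p(\delta)\lesssim\delta^{-N-1}$.

Next, we decompose $m_j(\lambda)\psi(t\lambda)$ by means of the functions $\chi(2^{-k}\lambda)$. Then (\ref{uneechelle}), (\ref{somme}) and (\ref{Sobolev}) give $[m_j]_p\lesssim2^{-\varepsilon j}\|m\|_{s',\gamma}$. Lemma \ref{Mellin} with $\omega=0$ proves the first item.

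Assume (a). The linear maps $F\mapsto F(2^{-k}L)$ send the Fr\'echet space of smooth functions supported in $[1/8,8]$ into the bounded operators on $L^p$. They are continuous by the closed graph theorem, hence equicontinuous by the Banach-Steinhaus theorem. Writing any $t>0$ as $\sigma2^{-k}$ with $1\leq\sigma<2$, we obtain (\ref{uneechelle}) with $\gamma=\infty$ and some $s$. The first item then gives (c).

Assume (c). The self-adjoint sums $\sum\pm\varphi(2^{-k}L)$ are uniformly bounded on $L^p$ and $L^{p'}$. Property (b) follows from Khintchine's inequality and from the argument (\ref{dualite}), applied to $u-\Pi u$.

Assume (b). Since $\Pi=\lim_{t\to\infty}E_t$ is a contraction on $L^p$, property (a) holds for every function $\varphi$ as in (b). Fix one of them. Let $F\in C_0^\infty(0,\infty)$, which we may take real, and let $\widetilde F=F-F(2^{-j}\cdot)$. Then $\varphi+\widetilde F$ is also as in (b), so (a) holds for $\widetilde F$. Choose a finite sum $\Phi$ of dyadic dilates of $\varphi$ which equals $1$ on the support of $F$. For $j$ large, $\Phi\widetilde F=F$, so (a) holds for $F$. \finpreuve

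\noindent {\it Proof of Theorem \ref{theoangle}.} The inequality $\omega_p(L)\leq\omega_p^\infty(L)$ is obtained by taking $m(\lambda)=z/(z-\lambda)$, since $\Pi$ is bounded on $L^p$. Conversely, if $\omega_p(L)<\theta<\pi/2$, then $K_p(\theta)<\infty$. Proposition \ref{log} with $A=CB$ shows that $\omega_p^\infty(L)\leq\theta$. This proves the first item.

For the second one, let $\zeta=e^{i(\pi/2-\omega)}$. If $\arg z=\omega+\delta$ with $\delta>0$ small, then ${\rm Re}(\zeta z)=-|z|\sin\delta$ and
$$ (z-L)^{-1}=-\zeta\int_0^\infty e^{u\zeta z}e^{-u\zeta L}du . $$
Arguing in the same way in the lower half plane, we get $K_p(\omega+\delta)\lesssim\delta^{-1}$.

Normalize $\|m_+\|_{s,2}+\|m_-\|_{s,2}=1$ and fix $s_0\in(1/2,s)$. The restrictions of $m_j$ to the two boundary rays are the functions $(m_\pm)_j$. By (\ref{Sobolev}) and the three lines theorem, $|m_j|\lesssim2^{-\varepsilon j}$ and $|m|\lesssim1$ on $\Sigma_\omega$.

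Let $h(z)=m_j(z)\psi(tz)$, and let $h_\pm(\lambda)=h(e^{\pm i\omega}\lambda)$, extended by $0$ for $\lambda\leq0$. The $L^1$ norm of the Fourier transform is invariant under dilations, and is controlled by the $W^{s_0,2}$ norm. Hence (\ref{somme}) and (\ref{Sobolev}) give $\|\widehat{h_\pm}\|_{L^1(\Ra)}\lesssim2^{-\varepsilon j}$. For $x>0$, Cauchy's formula on $\partial\Sigma_\omega$ reads
$$ h(x)=\frac1{2\pi i}\int_0^\infty\Big(\frac{h_-(\lambda)}{\lambda-e^{i\omega}x}-\frac{h_+(\lambda)}{\lambda-e^{-i\omega}x}\Big)d\lambda . $$
We insert $(\lambda-e^{-i\omega}x)^{-1}=-i\int_0^\infty e^{iu\lambda}e^{-u\zeta x}du$ and its complex conjugate, and find
$$ h(x)=\frac1{2\pi}\int_0^\infty\Big(\widehat{h_+}(-u)e^{-u\zeta x}+\widehat{h_-}(u)e^{-u\bar\zeta x}\Big)du . $$
This remains true for $x=0$ by continuity, so we can substitute $L$ for $x$. The assumption on the semigroup then gives $[m_j]_p\lesssim2^{-\varepsilon j}$, and Lemma \ref{Mellin} completes the proof. \finpreuve

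\subsection{Proof of Corollary \ref{corosym}}

The operator $L$ is the weighted Laplacian $-\phi^{-2}{\rm div}(\phi^2\nabla\,\cdot)$, so it is dominated. By Theorem \ref{theoHorm}, it suffices to prove (\ref{uneechelle}) with $\gamma=2$ and any $s>D/2$, where $D=\max(n,\nu)$. This single scale estimate is obtained as in \cite{CGHM}; we give the argument since $\Gamma$ and $\phi$ are arbitrary.

Let $\Xi$ be the Harish-Chandra function and $o$ the origin of $G/K$. Let $v(R)=R^n$ for $R\leq1$ and $v(R)=R^\nu$ for $R\geq1$. We use three known facts.
\begin{itemize}
\item By Karpelevich's theorem (see \cite{GJT}), the lift of $\phi$ to $G/K$ is a Poisson integral with spectral parameter $0$. Hence $\int_K\phi(gky)\,dk=\phi(go)\,\Xi(y)$.
\item By the estimate of $\Xi$ in \cite{Anke}, $\int_{B(o,R)}\Xi^2\lesssim v(R)$.
\item By the Plancherel and Gindikin-Karpelevich formulas \cite{Helg}, the kernel $\kappa$ of $f(\sqrt{-\Delta-\lambda_*})$ on $G/K$ satisfies
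$$ \|\kappa(o,\cdot)\|_2^2\lesssim\int_0^\infty|f(\xi)|^2\frac{d\xi}{\xi\,v(1/\xi)} . $$
\end{itemize}
Assume that $f$ is an even Schwartz function with $\hat f$ supported in $[-R,R]$. By the finite speed of propagation, $\kappa$ is supported within distance $R$ of the diagonal, and the kernel on $\Ma$ is the sum of its translates under $\Gamma$. Therefore
$$ \|f(\sqrt L)\|_{\infty\to\infty}\leq\sup_x\int_{G/K}|\kappa(x,y)|\frac{\phi(y)}{\phi(x)}dy=\int_{G/K}|\kappa(o,y)|\,\Xi(y)\,dy\lesssim v(R)^{1/2}\|\kappa(o,\cdot)\|_2 . $$
By symmetry and interpolation, the same bound holds on every $L^p$.

Now let $F\in C_0^\infty(1/4,4)$ and $f(\xi)=F(\xi^2)$, and write $f=\sum f_j$ with $\hat f_j=\beta_j\hat f$. We apply the last bound to $f_j(\sqrt t\,\cdot)$, with $R=2^{j+1}\sqrt t$. Since $v(2^{j+1}\sqrt t)/v(\sqrt t/\xi)\lesssim2^{jD}\xi(1+\xi)^{D-1}$, we get
$$ \|f_j(\sqrt{tL})\|_{p\to p}\lesssim2^{jD/2}\big\|(1+|\xi|)^{(D-1)/2}f_j\big\|_{L^2(\Ra)}\lesssim2^{j(D/2-s)}\|F\|_{W^{s,2}}, $$
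where the last step uses that $f$ is supported in $[-2,2]$. Summing over $j$ gives (\ref{uneechelle}). \finpreuve

\appendix

\section{Proof of Proposition \ref{contre}}

\noindent {\bf Construction.} Let $\mathbb T$ be the $3$-regular tree, with the counting measure, a root $o$ and the adjacency operator $\mathcal A$. Enumerate its vertices as $(x_k)_{k\geq1}$, and choose a complete geodesic $\mathcal G_k\simeq\Za$ through $o$ and $x_k$. Let $\mathcal A_k$ be the adjacency operator of $\mathcal G_k$, extended by $0$ on the other vertices. Its spectrum is $[-2,2]$, and $|\mathcal A_ku|\leq\mathcal A|u|$.

Let $(e_k)_{k\geq1}$ be the Rademacher functions on $[0,1]$, and let $\Pi_k$ be the orthogonal projection onto $e_k$. On $L^2(\mathbb T\times[0,1])$, we define
$$ L=\sum_{k\geq1}2^k(8+\mathcal A_k)\otimes\Pi_k+1\otimes\Big(1-\sum_{k\geq1}\Pi_k\Big). $$
By Khintchine's inequality, $\sum\Pi_k$ is bounded on $L^p$ and $\|\sum u_ke_k\|_p\approx\|(u_k)\|_{\ell^p(\mathbb T;\ell^2)}$. Hence $\|m(L)\|_{p\to p}$ is comparable to $|m(1)|$ plus the norm of
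$$ (u_k)\mapsto\big(m(2^k(8+\mathcal A_k))u_k\big)\qquad\mbox{on }\ \ell^p(\mathbb T;\ell^2). $$

\noindent {\bf The calculus on $\Sigma_{\pi/6}$.} This sector contains the disc $|z-8|<4$. If $m$ is holomorphic and bounded by $1$ on it, then Cauchy's estimates give
$$ |m(2^k(8+\mathcal A_k))u_k|\leq\sum_{j\geq0}4^{-j}\mathcal A^j|u_k| . $$
The operator on the right is positive, independent of $k$, and of norm at most $4$ on $\ell^p(\mathbb T)$. It is thus bounded on $\ell^p(\mathbb T;\ell^2)$. This proves that $\omega_p^\infty(L)\leq\pi/6$, and that $(1+tL)^{-1}$ is uniformly bounded on $L^p$.

\medskip

\noindent {\bf Single scale bounds.} If $F\in C_0^\infty(1/4,4)$, only a bounded number of indices $k$ contribute to $F(tL)$, and $2^kt\approx1$ for each of them. The operator $F(2^kt(8+\mathcal A_k))$ is a scalar outside $\mathcal G_k$. On $\mathcal G_k$, it is the convolution with symbol $F(2^kt(8+2\cos\xi))$. Since periodic $C^1$ functions have summable Fourier coefficients, $\|F(tL)\|_{p\to p}\lesssim\|F\|_{C^1}$. This gives (a). By the computation following (\ref{resolvante}), it also gives $\omega_p(L)=0$.

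\medskip

\noindent {\bf Imaginary powers.} By duality we may assume that $p<2$. For $s>0$, write
\begin{equation}
(8+2\cos\xi)^{is}=\sum_{j\in\Za}\kappa_s(j)e^{ij\xi},\qquad\kappa_s(-j)=\kappa_s(j). \label{Fourier}
\end{equation}
Let $N_j\approx2^j$ be the number of vertices at distance $j\geq0$ from $o$. Take $u_k=\delta_o$ if $d(o,x_k)=j$, and $u_k=0$ otherwise. The norm of $(u_k)$ in $\ell^p(\mathbb T;\ell^2)$ is $N_j^{1/2}$. For each such $k$, the function $(2^k(8+\mathcal A_k))^{is}u_k$ has modulus $|\kappa_s(j)|$ at $x_k$. The image of $(u_k)$ thus has norm at least $N_j^{1/p}|\kappa_s(j)|$, so that
$$ |\kappa_s(j)|\lesssim2^{-|j|(1/p-1/2)}\|L^{is}\|_{p\to p}. $$
Fix $0<y<(1/p-1/2)\log2$. By analytic continuation, (\ref{Fourier}) holds at $\xi=\pi/2+iy$, where its right hand side is $O(\|L^{is}\|_{p\to p})$. Its left hand side is $(8-2i\sinh y)^{is}$. Hence
$$ \|L^{is}\|_{p\to p}\gtrsim e^{\theta_0s},\qquad\theta_0=\arctan\Big(\frac{\sinh y}4\Big)>0 . $$
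Since $|z^{is}|\leq e^{\theta s}$ on $\Sigma_\theta$, we conclude that $\omega_p^\infty(L)\geq\theta_0$. Since $\|\lambda^{is}\|_{(N)}\lesssim(1+s)^N$, property (c) fails. \finpreuve

\begin{thebibliography}{99}

\bibitem{Anke} {\sc J.-Ph. Anker}, {\it La forme exacte de l'estimation fondamentale de Harish-Chandra}, C. R. Acad. Sci. Paris 305, 371-374 (1987).

\bibitem{Bo1} {\sc J.-M. Bouclet}, {\it Littlewood-Paley decompositions on manifolds with ends}, Bull. Soc. Math. France 138, 1-37 (2010).

\bibitem{Bo2} {\sc J.-M. Bouclet}, {\it Semi-classical functional calculus on manifolds with ends and weighted $L^p$ estimates}, Ann. Inst. Fourier 61 (2011).

\bibitem{Bo3} {\sc J.-M. Bouclet}, {\it Strichartz estimates on asymptotically hyperbolic manifolds}, Anal. PDE 4, 1-84 (2011).

\bibitem{Burk} {\sc D. L. Burkholder}, {\it Distribution function inequalities for martingales}, Ann. Probab. 1, 19-42 (1973).

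\bibitem{BGT} {\sc N. Burq, P. G\'erard, N. Tzvetkov}, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126, 569-605 (2004).

\bibitem{Carb} {\sc A. Carbery}, {\it Variants of the Calder\'on-Zygmund theory for $L^p$-spaces}, Rev. Mat. Iberoamericana 2, 381-396 (1986).

\bibitem{CaDr} {\sc A. Carbonaro, O. Dragi\v cevi\'c}, {\it Functional calculus for generators of symmetric contraction semigroups}, Duke Math. J. 166, 937-974 (2017).

\bibitem{CJLL} {\sc R. Chen, R. Jiang, B. Li, H.-Q. Li}, {\it The Coulhon-Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

\bibitem{Cowl} {\sc M. Cowling}, {\it Harmonic analysis on semigroups}, Ann. of Math. 117, 267-283 (1983).

\bibitem{CDMY} {\sc M. Cowling, I. Doust, A. McIntosh, A. Yagi}, {\it Banach space operators with a bounded $H^\infty$ functional calculus}, J. Austral. Math. Soc. 60, 51-89 (1996).

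\bibitem{CGHM} {\sc M. Cowling, S. Giulini, A. Hulanicki, G. Mauceri}, {\it Spectral multipliers for a distinguished Laplacian on certain groups of exponential growth}, Studia Math. 111, 103-121 (1994).

\bibitem{DOS} {\sc X. T. Duong, E. M. Ouhabaz, A. Sikora}, {\it Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196, 443-485 (2002).

\bibitem{GJT} {\sc Y. Guivarc'h, L. Ji, J. C. Taylor}, {\it Compactifications of symmetric spaces}, Birkh\"auser (1998).

\bibitem{HaPa} {\sc M. Haase, F. Pannasch}, {\it Holomorphic H\"ormander-type functional calculus on sectors and strips}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{Hebi} {\sc W. Hebisch}, {\it Calder\'on-Zygmund decompositions on amenable groups}, preprint (2018).

\bibitem{HeSt} {\sc W. Hebisch, T. Steger}, {\it Multipliers and singular integrals on exponential growth groups}, Math. Z. 245, 37-61 (2003).

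\bibitem{Helg} {\sc S. Helgason}, {\it Groups and geometric analysis}, Academic Press (1984).

\bibitem{HSTZ} {\sc X. Huang, C. D. Sogge, Z. Tao, Z. Zhang}, {\it Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.

\bibitem{JeNa} {\sc A. Jensen, S. Nakamura}, {\it $L^p$-mapping properties of functions of Schr\"odinger operators and their applications to scattering theory}, J. Math. Soc. Japan 47, 253-273 (1995).

\bibitem{Kalt} {\sc N. J. Kalton}, {\it A remark on sectorial operators with an $H^\infty$-calculus}, Contemp. Math. 321, 91-99 (2003).

\bibitem{KLW} {\sc N. J. Kalton, E. Lorist, L. Weis}, {\it Euclidean structures and operator theory in Banach spaces}, Mem. Amer. Math. Soc. 288 (2023).

\bibitem{Krie} {\sc C. Kriegler}, {\it Analyticity angle for non-commutative diffusion semigroups}, J. London Math. Soc. 83, 168-186 (2011).

\bibitem{KrWe} {\sc C. Kriegler, L. Weis}, {\it Spectral multiplier theorems via $H^\infty$ calculus and $R$-bounds}, Math. Z. 289, 405-444 (2018).

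\bibitem{LLL} {\sc B. Li, J. Li, J. Li}, {\it A geometry-independent endpoint estimate for the Littlewood-Paley $g$-function generated by the Poisson semigroup}, arXiv:2610.21847.

\bibitem{LiPe} {\sc V. A. Liskevich, M. A. Perelmuter}, {\it Analyticity of submarkovian semigroups}, Proc. Amer. Math. Soc. 123, 1097-1104 (1995).

\bibitem{Seeg} {\sc A. Seeger}, {\it Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. 308, 259-272 (1988).

\bibitem{SYY} {\sc A. Sikora, L. Yan, X. Yao}, {\it Spectral multipliers, Bochner-Riesz means and uniform Sobolev inequalities for elliptic operators}, Int. Math. Res. Not. (2018).

\bibitem{Stei} {\sc E. M. Stein}, {\it Topics in harmonic analysis related to the Littlewood-Paley theory}, Princeton Univ. Press (1970).

\bibitem{Sull} {\sc D. Sullivan}, {\it Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25, 327-351 (1987).

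\bibitem{Tayl} {\sc M. Taylor}, {\it $L^p$ estimates on functions of the Laplace operator}, Duke Math. J. 58, 773-793 (1989).

\end{thebibliography}
\end{document}
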